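\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}

\title[Collapse and the Chandrasekhar limit]{Gravitational collapse and the Chandrasekhar limit for viscous white dwarfs and supermassive stars with large symmetric data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
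We prove that every spherically symmetric viscous white dwarf whose mass is at least the Chandrasekhar mass collapses, in finite or infinite time, and that every lighter one converges to the hydrostatic equilibrium. The setting is the vacuum free boundary problem for the compressible Navier-Stokes-Poisson equations, with finite-energy data of arbitrary size. We also classify the motions of viscous supermassive stars, for which $\ga=4/3$. They collapse above the critical mass and expand self-similarly like $t^{1/4}$ below it. At the critical mass they either collapse or converge to a Lane-Emden star, and the Lane-Emden stars are nonlinearly stable.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
The density of a spherical star at rest solves
\begin{equation}\label{static}
p(\bar\rho)_r+4\pi\cG\bar\rho\, r^{-2}\int_0^r s^2\bar\rho(s)ds=0,
\end{equation}
where $p$ is the pressure and $\cG$ is the gravitational constant. This paper concerns two kinds of stars for which pressure and gravity scale alike under strong compression. By a {\em white dwarf} we mean a star with
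\begin{equation}\label{WD}
\begin{split}
&p\in C^1((0,\infty)),\qquad sp'(s)>\tfrac43p(s)>0\ \ {\rm for}\ s>0,\\
&\lim_{s\to0+}s^{-\ga}p(s)\in(0,\infty)\ \text{ for some }\ga>\tfrac43,\qquad \lim_{s\to\infty}s^{-4/3}p(s)=\cK\in(0,\infty).
\end{split}
\end{equation}
Chandrasekhar's equation of state, which in suitable units is $p'(s)=\frac43s^{2/3}(1+s^{2/3})^{-1/2}$ with $p(0)=0$, satisfies \eqref{WD} with $\ga=5/3$. By a {\em supermassive star} we mean a star with
\begin{equation}\label{SM}
p(s)=\cK s^{4/3},\qquad \ga=4/3.
\end{equation}
For \eqref{SM}, the bounded solutions of \eqref{static} are the {\em Lane-Emden stars} of index three. They have finite radius, they are dilations of one another, and they share the same mass
$$M_c=4\pi\,(\cK/\pi\cG)^{3/2}\times2.018\ldots,$$
the Chandrasekhar mass (cf. \cite{Ch}). Below this mass one has the following equilibria.

\begin{proposition}\label{prop1}
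Let $0<M<M_c$. Assume either \eqref{WD} and $\la=0$, or \eqref{SM} and $\la>0$. Then there are a unique $\bar R>0$ and a unique bounded positive solution $\bar\rho$ of \eqref{static} on $(0,\bar R)$ with mass $M$ and surface pressure $p(\bar\rho(\bar R))=\la$.
\end{proposition}

For Chandrasekhar's law this is classical (cf. \cite{AB,LY}); a short proof is included in Section \ref{s-pre}. A white dwarf with $M\ge M_c$ has no equilibrium. The usual interpretation is dynamical: a light star settles down, and a heavy star collapses. The static theory does not prove this. A heavy star could pulsate forever, disperse, or throw off its excess mass and leave a stable core. The virial identity does not exclude these motions, since the kinetic energy enters it with the unfavorable sign.

For viscous stars, Luo, Wang and Zeng \cite{LWZ} proved that the white dwarf equilibria attract small symmetric perturbations. They left aside the supermassive stars, whose equilibria have zero energy and are neutrally stable at the linear level (cf. \cite{We}). In this article we study the same free boundary problem with no smallness assumption and for all masses. We show that the mass alone decides the fate of a viscous white dwarf, and we determine the behavior of supermassive stars as well.

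\subsection{Formulation of the problem and main theorems}
Let $\nu_1,\nu_2>0$ be the shear and bulk viscosities, and $\nu=4\nu_1/3+\nu_2$. The density $\rho$, the velocity $u$ and the radius $R(t)$ satisfy
\begin{subequations}\label{NSP}
\begin{align}
&(r^2\rho)_t+(r^2\rho u)_r=0&&{\rm in}\ (0,R(t)),\\
&\rho(u_t+uu_r)+p_r+\frac{4\pi\cG\rho}{r^2}\int_0^rs^2\rho\,ds=\nu\Big[\frac{(r^2u)_r}{r^2}\Big]_r&&{\rm in}\ (0,R(t)),\label{NSP-b}\\
&p=\frac43\nu_1\Big(u_r-\frac ur\Big)+\nu_2\Big(u_r+2\frac ur\Big),\quad \dot R=u&&{\rm at}\ r=R(t),\label{NSP-c}\\
&u(0,t)=0,\qquad(\rho,u,R)|_{t=0}=(\rho_0,u_0,R_0).
\end{align}
\end{subequations}
When the density vanishes at the surface, this is the problem of \cite{LWZ,LXZ}. We assume only that
\begin{equation}\label{data}
\rho_0>0\ \text{ a.e. in }(0,R_0),\qquad\int_0^{R_0}\big(\rho_0^{4/3}+\rho_0u_0^2\big)r^2dr<\infty,
\end{equation}
and we write $M=4\pi\int_0^{R_0}\rho_0r^2dr$.

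Large solutions need not remain smooth at the center, so we work with weak solutions in mass coordinates. Set $m=M/4\pi$, $m_c=M_c/4\pi$, $g=4\pi\cG$ and $I=(0,m)$. For $x\in I$, let $r(x,t)$ be the radius enclosing the mass $4\pi x$, and put $\tau=1/\rho$ and $k=\rho^{1/3}$. To allow a cavity to open at the center, we add massless particles $x\in(-1,0)$. On them $\tau$ is independent of $x$, and $p=0$. With $J=(-1,m)$,
$$r^3(x,t)=3\int_{-1}^x\tau(y,t)dy\quad(x\in J),\qquad R(t)=r(m,t),\qquad u=r_t.$$
The initial value $\tau_0$ vanishes on $(-1,0)$. Let $h(k)=\int_0^{k^3}s^{-2}p(s)ds$, and
\begin{align*}
&K=\frac12\int_Iu^2dx,\quad U=\int_Ih(k)dx,\quad W=\int_I\frac{gx}rdx,\quad\cN=\int_Ik\,dx=\int_0^R\rho^{4/3}r^2dr,\\
&F=U-W,\quad E=K+F,\quad D=\int_J\Big[\nu_2\Big(\frac{\tau_t}\tau\Big)^2+\frac43\nu_1\Big(\frac{\tau_t}\tau-3\frac{\dot R}R\Big)^2\Big]\tau\,dx.
\end{align*}
Thus $4\pi E$ is the total energy and $4\pi D$ is the viscous dissipation. With $x_+=\max\{x,0\}$, set
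$$P=\int_{x_+}^m\frac{gy}{r^4}dy,\qquad B=\int_{x_+}^m\frac u{r^2}dy,\qquad Q=\int_{x_+}^m\frac{2u^2}{r^3}dy,\qquad\sigma=\nu\frac{\tau_t}\tau-4\nu_1\frac{\dot R}R.$$
Equation \eqref{NSP-b} becomes $r^{-2}u_t+(p-\nu\tau_t/\tau)_x+gxr^{-4}=0$. Integrating it over $(x,m)$ and using \eqref{NSP-c} gives
\begin{equation}\label{eq}
B_t=p-P-Q-\sigma.
\end{equation}
Multiplying it instead by $r^3$ and integrating gives the virial identity
\begin{equation}\label{vir}
\dot Y=2K+3\int_Ip\tau\,dx-W,\qquad{\rm where}\quad Y=\int_Iru\,dx+\nu_2R^3.
\end{equation}

\begin{definition}\label{def}
A {\em weak solution} on $[0,T)$ is a function $\tau\ge0$ as above, attaining the initial data, with the following properties.
\begin{enumerate}
\item[(a)] $\sqrt\tau\in H^1_{loc}([0,T);L^2(J))$, and $\tau(x,\cdot)$ has no zeros for a.e. $x\in I$. The velocity is weakly continuous from $[0,T)$ to $L^2(I)$, and $\cN$ is locally bounded.
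\item[(b)] For a.e. $x\in J$, \eqref{eq} holds in distributions on $\{t:\tau(x,t)>0\}$. Also, \eqref{vir} holds.
\item[(c)] There is a function $\cE\ge E$, equal to $E$ at $t=0$ and at a.e. $t$, such that $\cE(t)+\int_0^tD\,ds$ is nonincreasing.
\end{enumerate}
The solution is {\em maximal} if $T=\infty$ or $\limsup_{t\to T}\cN(t)=\infty$.
\end{definition}

Strong solutions, such as those of \cite{LWZ}, are weak solutions. Conversely, weak solutions satisfy the three-dimensional equations in distributions, including at the center; see the comment after Lemma \ref{l-mult}. We say that a solution {\em collapses} if
\begin{equation}\label{coll}
\cN(t)\to\infty\quad{\rm and}\quad r(x,t)\to0\ \text{ for every }x<m_c,\qquad{\rm as}\ t\to T.
\end{equation}
In that case a mass of at least $M_c$ concentrates at the origin. We say that it {\em converges to} an equilibrium $\bar\rho=1/\bar\tau$ if $T=\infty$ and, as $t\to\infty$,
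$$K\to0,\qquad\|\tau-\bar\tau\|_{L^1(J)}\to0,\qquad\rho\to\bar\rho\ \ {\rm in}\ L^1\cap L^{4/3}(\mathbb R^3).$$
Here $\bar\tau=0$ on $(-1,0)$. Since $|r^3-\bar r^3|\le3\|\tau-\bar\tau\|_{L^1(J)}$, all particle paths and the free boundary then converge uniformly. Some statements use the condition
\begin{equation}\label{PV}
\tau_0(x)\le N(m-x)^{-1/\ga}\quad{\rm for}\ 0<m-x\le1/N,
\end{equation}
with some constant $N$. It holds for a physical vacuum, where $\rho_0^{\ga-1}$ is comparable to $R_0-r$ near $R_0$.

\begin{theorem}\label{th1}
Assume \eqref{WD} or \eqref{SM}. For all data satisfying \eqref{data}, problem \eqref{NSP} has a maximal weak solution. If $M<M_c$, every maximal weak solution is global. If a maximal weak solution has $T<\infty$, then it collapses, and $r(x,t)\le C(x)(T-t)^{2/3}$ for $x<m_c$.
\end{theorem}

The next two theorems are the main results.

\begin{theorem}[White dwarfs]\label{th2}
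Assume \eqref{WD} and \eqref{data}, and consider any maximal weak solution.
\begin{enumerate}
\item[(i)] If $M\ge M_c$, the solution collapses. If $M>M_c$ and $T=\infty$, there are $c,C>0$ such that
\begin{equation}\label{rate}
E(t)\le C-ct^{3/8},\qquad r(x,t)\le C(x)(1+t)^{-3/8}\ \ {\rm for}\ x<m_c.
\end{equation}
\item[(ii)] If $M<M_c$, the solution converges to the equilibrium of mass $M$, and $0\le E(t)-F(\bar\tau)\le C(1+t)^{-1}$. If \eqref{PV} holds, then
$$E(t)-F(\bar\tau)\le C(1+t)^{-2+1/\ga},\qquad\|\tau-\bar\tau\|_{L^1(J)}\le C(1+t)^{-1+1/\ga}.$$
\end{enumerate}
\end{theorem}

\begin{theorem}[Supermassive stars]\label{th3}
Assume \eqref{SM} and \eqref{data}, and consider any maximal weak solution.
\begin{enumerate}
\item[(i)] If $M>M_c$, the solution collapses.
\item[(ii)] If $M<M_c$, let $(\bar\rho,\bar R)$ be given by Proposition \ref{prop1} with $\la=3\nu_2/4$. Then, as $t\to\infty$,
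$$t^{-1/4}R(t)\to\bar R,\qquad t^{3/4}\rho(t^{1/4}\,\cdot\,,t)\to\bar\rho\ \ {\rm in}\ L^1\cap L^{4/3}(\mathbb R^3).$$
\item[(iii)] Let $M=M_c$ and assume \eqref{PV}. If $Y\le0$ on $[0,T)$, the solution collapses. Otherwise, and in particular if $\int_0^{R_0}\rho_0u_0r^3dr>-\nu_2R_0^3$, it converges to a single Lane-Emden star $\bar\tau$, with
$$0\le E(t)\le C(1+t)^{-5/4},\qquad\|\tau-\bar\tau\|_{L^1(J)}\le C(1+t)^{-1/4}.$$
\item[(iv)] Let $M=M_c$, and assume \eqref{PV} and $1/N\le R_0\le N$. There are $\ep_0,C>0$, depending on the data only through $N$, such that $E(0)\le\ep_0$ implies $Y(0)>0$ and
$$\sup_{t\ge0}\|\tau(\cdot,t)-\bar\tau_{R_0}\|_{L^1(J)}\le CE(0)^{1/5}.$$
Here $\bar\tau_{R_0}$ is the Lane-Emden star of radius $R_0$.
\end{enumerate}
\end{theorem}

The collapse statements require no condition on the energy or on the velocity. They apply, for example, to a star that is initially exploding at an arbitrarily high speed. We do not decide whether the collapse time is finite, and the exponent $3/8$ is not claimed to be sharp. We also do not know whether the first alternative in Theorem \ref{th3}(iii) occurs. Uniqueness of weak solutions is not asserted; the theorems hold for all of them.

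The difficulty in the collapse problem is that neither the kinetic nor the internal energy is bounded. We use two estimates that involve neither of them. The first comes from adding a {\em bounded} function of $B$ to $\ln\tau$. It shows that a white dwarf can gain volume only by dissipating a comparable amount of energy. The second is a virial inequality modeled on the multiplier $r^2/\bar r(x)$, where $\bar r$ is a Lane-Emden profile. For this multiplier the gravitational term is a constant, the pressure term is bounded by a smaller constant when $M>M_c$, and the kinetic term is bounded by $D$. Hence a heavy star cannot stop dissipating energy.

\subsection{Review of related results}
Local strong solutions of the viscous problem were constructed in \cite{Ja}. Asymptotic stability under small symmetric perturbations was proved in \cite{LXZ} for polytropes with $4/3<\ga<2$, in \cite{LWZ} for white dwarfs and all $\ga>4/3$, and in \cite{CLW} under a sharp linear stability condition, which fails for \eqref{SM}. These works control stronger norms than we do. For Chandrasekhar's law, the rates $t^{-7/5}$ for the energy and $t^{-2/5}$ for the radius in Theorem \ref{th2}(ii) are the endpoints of the rates in \cite{LWZ}. Instability for $6/5<\ga<4/3$ was shown in \cite{JT}, and stabilization of large flows around a hard core was studied in \cite{DZ}. Global weak solutions and expansion of the support were obtained in \cite{KL,Cao} for $6/5<\ga\le4/3$, under restrictions that for $\ga=4/3$ force $M<M_c$. Theorem \ref{th3}(ii) gives the exact rate and profile of the expansion for problem \eqref{NSP}.

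Without viscosity, global symmetric weak solutions exist for white dwarfs with $M<M_c$ \cite{CHLWW}; see also \cite{CCL}. The known collapse results are constructions of particular solutions. These include the homologous solutions for \eqref{SM} in \cite{GW}, the continued collapse for $\ga<4/3$ in \cite{GHJ}, and the recent solutions of Chen and Lin \cite{CL}, which collapse in finite time for Chandrasekhar's law and masses slightly above $M_c$. Inviscid supermassive stars of positive energy can expand to infinity, so their equilibria are unstable \cite{DLYY,HJ}. By Theorem \ref{th3}(iv), viscosity removes this instability at fixed mass.

The closest analogue of Theorem \ref{th2}(i) known to us is the blowup of all radial solutions of supercritical mass for the critical Keller-Segel equation \cite{BK}. Its proof uses a comparison principle, which \eqref{NSP} lacks. The use of the integrated momentum equation \eqref{eq} as an ordinary differential equation along particle paths goes back to \cite{KS}, and it also appears in \cite{LXZ,LWZ}. Our energy identity \eqref{id} is related to the use of Jensen's inequality along the radial mass transport in \cite{CCH}.

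\section{Proof of Theorems \ref{th1}--\ref{th3}}

The two estimates behind the collapse of white dwarfs are the following.

\begin{proposition}\label{prop2}
Assume \eqref{WD}. For every weak solution,
\begin{equation}\label{A}
R^3(t)\le C\Big(1+R_0^3+\int_0^tD\,ds\Big),\qquad0\le t<T.
\end{equation}
If $M>M_c$, then also
\begin{equation}\label{Bb}
\int_t^{t+1}D\,ds\ge c\Big(1+\max_{[t,t+1]}R\Big)^{-5},\qquad0\le t<T-1.
\end{equation}
The constants $c,C>0$ depend only on $p,\nu_1,\nu_2,\cG$ and $M$.
\end{proposition}

Let $M>M_c$ and $T=\infty$, and put $S(t)=1+\int_0^tD\,ds$. Summing \eqref{Bb} and using \eqref{A} gives $S(n)\ge cnS(n)^{-5/3}$. Hence $S(t)\ge ct^{3/8}$ and $E(t)\le C-ct^{3/8}$. Since $-E\le W\le C\cN$ by \eqref{sharp} below, the bound \eqref{en} yields \eqref{coll} and \eqref{rate}. Together with Theorem \ref{th1}, this proves Theorem \ref{th2}(i) for $M>M_c$.

Section \ref{s-pre} contains preliminaries. Proposition \ref{prop2} and the case $M=M_c$ are proved in Section \ref{s-col}, Theorem \ref{th2}(ii) in Section \ref{s-dec}, and Theorem \ref{th3} in Section \ref{s-sm}. Weak solutions are constructed in Section \ref{s-ex}.

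\subsection{Preliminaries}\label{s-pre}

{\em Notation}. We write $a\les b$ for $a\le Cb$ with $C$ independent of $x$ and $t$, and $a\sim b$ for $a\les b\les a$. An integral with no domain and no differential is taken over $J$ in $x$, and $\|b\|^2=\int b^2\tau$. Fix $0\le\vartheta\in C_c^\infty(0,1)$ with integral one. For functions $f$ and $\la$ of time, set
$$[f]_t=\int_t^{t+1}\vartheta(s-t)f(s)ds,\qquad d^2=\int_t^{t+1}D\,ds,\qquad d_\la^2=\int_t^{t+1}\|\sigma-\la\|^2ds.$$
Note that $|[\dot f]_t|\les\int_t^{t+1}|f|ds$. A {\em configuration} is a nonnegative $\tau\in L^1(J)$ which is constant on $(-1,0)$ and has $\cN<\infty$. For $\la\ge0$ we put $V=\int\tau=R^3/3$ and $F_\la=F+\la V$. We also set
$$\alpha=\frac{\ga-1}{2\ga-1},\qquad\beta=\frac{4\nu_1}\nu\in(0,3),\qquad\mathcal I_\ep=\int_{I\cap\{r>\ep\}}\frac{dx}r.$$

For both pressure laws, $p(s)\sim\min\{s^\ga,s^{4/3}\}$, and $h'(k)=3k^{-4}p(k^3)$ is nondecreasing with limit $3\cK$. Under \eqref{WD}, $h''>0$. The Cauchy inequality and $r^2u=\int_{-1}^x\tau_tdy$ give
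\begin{equation}\label{u}
\int_{-1}^x|\tau_t|dy\les r^{3/2}D^{1/2},\qquad ru^2\les D,\qquad|\partial_tr^{3/2}|\les D^{1/2},\qquad\|\sigma\|^2\le\nu D.
\end{equation}
H\"older's inequality applied to $x=\int_0^xk^{3/4}\tau^{1/4}dy$ gives
\begin{equation}\label{r}
\frac1{r(x)}\les x^{-4/3}\int_0^xk\,dy\le x^{-4/3}\cN,\qquad x\in(0,m].
\end{equation}
If $\psi=\int_{-1}^x\eta\,dy$, then by Fubini's theorem
\begin{equation}\label{fub}
\int P\eta=\int_I\frac{gx\psi}{r^4}dx;\qquad\text{in particular}\quad3\int P\tau=W.
\end{equation}
It follows from \eqref{r} and \eqref{fub} that
\begin{equation}\label{cen}
\int_{\{r<\ep\}}P\tau\,dx\les\int_I\frac xr\min\Big\{1,\frac{\ep^3}{r^3}\Big\}dx\les\cN(\ep\cN)^{1/2}.
\end{equation}
Since $1/r$ is a convex function of $r^3$, two configurations satisfy, with $P=P[\tau]$,
\begin{equation}\label{Wc}
W(\tilde\tau)\ge W(\tau)-\int P(\tilde\tau-\tau).
\end{equation}

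{\em An identity for the potential energy}. Define the nonnegative functions
$$\fh(\tilde k,k)=h(\tilde k)-h(k)-h'(k)(\tilde k-k),\qquad\fq(\tilde\tau,\tau)=\tilde\tau-4\tau+3\tau^{4/3}\tilde\tau^{-1/3},$$
with $\fq(\tilde\tau,0)=\tilde\tau$. Let $\tau$ and $\tilde\tau$ be configurations with $\tilde\tau>0$ wherever $\tau>0$. Put $z=(\tau/\tilde\tau)^{1/3}$ on $\{\tau>0\}$ and $a(x)=\tilde r(x)/r(x)$. If $(p+P+\la)z\tau$ is integrable, where $p$ and $P$ refer to $\tau$, then
\begin{equation}\label{id}
\begin{split}
F_\la(\tilde\tau)-F_\la(\tau)={}&3\int(p-P-\la)(z-1)\tau+\int_I\fh(\tilde k,k)dx+\la\int\fq(\tilde\tau,\tau)\\
&+\int_I\frac{gx}{a(x)r^4(x)}\int_{-1}^x\fq\big(a(x)^{-3}\tilde\tau(y),\tau(y)\big)dy\,dx.
\end{split}
\end{equation}
Indeed, $h'(k)(\tilde k-k)=3p\tau(z-1)$ and $\tilde\tau-\tau=\fq(\tilde\tau,\tau)-3(z-1)\tau$. The inner integral in the last term equals $3a(x)\int_{-1}^xz\tau\,dy-r^3(x)$. By \eqref{fub}, the last term is therefore $3\int Pz\tau-W(\tilde\tau)$, and \eqref{id} follows.

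Apply \eqref{id} to the pressure \eqref{SM}, with $\la=0$ and $\tau$ a Lane-Emden star. Then $p=P$ on $I$ and $F(\tau)=0$. Hence $W\le3\cK\cN$ for all configurations with $m=m_c$. Rescaling $x$, we recover the known sharp inequality (cf. \cite{LY})
\begin{equation}\label{sharp}
\int_0^y\frac{gx}rdx\le3\cK\Big(\frac y{m_c}\Big)^{2/3}\int_0^yk\,dx,\qquad0<y\le m,
\end{equation}
with equality for a rescaled Lane-Emden star. Since $h(k)/k\to3\cK$, the energy inequality gives
\begin{equation}\label{en}
K(t)+\cN(t)+\int_0^tD\,ds\le C(y)\Big(1+\frac1{r(y,t)}\Big),\qquad0<y<\min\{m,m_c\}.
\end{equation}
If $m<m_c$, we may take $y=m$ in \eqref{sharp}, and the left side of \eqref{en} is bounded. By \eqref{r} and \eqref{en}, the two conditions in \eqref{coll} are equivalent.

Let $A=\int_0^yr\,dx\le y\,r(y,t)$. Then \eqref{en} implies
\begin{equation}\label{Aode}
|\dot A|\les1+A^{-1/2},
\end{equation}
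so $A^{3/2}$ is Lipschitz on bounded time intervals. If a maximal solution has $T<\infty$, then $m\ge m_c$ and $\liminf_{t\to T}A=0$. Hence $(y-x)r(x,t)\le A\les(T-t)^{2/3}$ for $0<x<y<m_c$. This proves Theorem \ref{th1}, except for existence.

{\em Proof of Proposition \ref{prop1}}. We look for a configuration with no cavity and $p(\bar\rho)=P[\bar\tau]+\la$ on $I$. Let $P^0=g(m^2-x^2)/(2L^4)$, and define $\tau^n$ on $I$ by
$$p(1/\tau^{n+1})=P^n+\la,\qquad P^{n+1}=P[\tau^{n+1}].$$
Since $\ga>4/3$ or $\la>0$, we have $\int\tau^1=o(L^3)$ as $L\to\infty$. Thus $P^1\ge P^0$ for large $L$, and by induction $\tau^n$ decreases. Moreover, $\tau^{n+1}$ minimizes $h(\tau^{-1/3})+(P^n+\la)\tau$ pointwise, so \eqref{Wc} gives $F_\la(\tau^{n+1})\le F_\la(\tau^n)$. By \eqref{sharp}, $\cN(\tau^n)$ is bounded. The limit $\bar\tau$ is therefore a configuration, and it solves the equation by monotone convergence.

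Suppose $\bar r\gtrsim x^b$ with $1/2<b\le4/3$. Then $\bar P\les x^{2-4b}$ and $\bar k\les x^{1/2-b}$, so $\bar r\gtrsim x^{b-1/6}$ by \eqref{r}. Starting from $b=4/3$, and weakening the exponent slightly to avoid $b=1/2$, we reach $b<1/2$. Thus $\bar P$ and $\bar\rho$ are bounded. Uniqueness follows from the next lemma. \hfill$\Box$

\begin{lemma}\label{l-coer}
Let $\bar\tau$ be an equilibrium as in Proposition \ref{prop1}, or a Lane-Emden star with \eqref{SM}, $m=m_c$ and $\la=0$. Then $\bar\tau$ minimizes $F_\la$. Suppose that a configuration $\tau$ satisfies $R,\cN\le N$ and $F_\la(\tau)-F_\la(\bar\tau)\le H\le N$. Then there is a number $a\sim1$, equal to $1$ except in the Lane-Emden case, such that
\begin{subequations}
\begin{align}
&\int(m-x+\la)\big(\sqrt\tau-\sqrt{a^3\bar\tau}\big)^2\les H,\label{co-a}\\
&\mathcal I_\ep\les1+H^{3/4}\ep^{-1/4}\quad\text{for all }\ep>0,\label{co-b}\\
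&\|\tau-a^3\bar\tau\|_{L^1(J)}\les H^\alpha\quad\text{if $\tau$ satisfies the bound in \eqref{PV}}.\label{co-c}
\end{align}
\end{subequations}
The constants depend on $\tau$ only through $N$.
\end{lemma}

{\em Proof}. We have $p(\bar\rho)=\bar P+\la\sim m-x+\la$ on $I$. Use \eqref{id} with $(\tau,\tilde\tau)$ replaced by $(\bar\tau,\tau)$. The first term vanishes. So $\bar\tau$ is a minimizer, and each of the other three terms is at most $H$.

By \eqref{r}, $a(x)\sim1$ on $[m/4,m]$. Also $\fq(s,\bar s)\gtrsim(\sqrt s-\sqrt{\bar s})^2$. Hence
$$\int_{m/4}^m\Delta(x)dx\les H,\qquad{\rm where}\quad\Delta(x)=\int_{-1}^x\big(\sqrt\tau-a(x)^{3/2}\sqrt{\bar\tau}\big)^2dy.$$
Choose $x_0\in(m/4,m)$ with $\Delta(x_0)\les H$, and put $a=a(x_0)$. The triangle inequality in $L^2(0,m/4)$ gives $|a(x)^{3/2}-a^{3/2}|^2\les\Delta(x)+H$. We may thus replace $a(x)$ by $a$, and \eqref{co-a} follows by Fubini's theorem. If $\la>0$ or $h''>0$, the other two terms of \eqref{id} give
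$$\int_0^{m/2}\min\{1,(\sqrt\tau-\sqrt{\bar\tau})^2\}dx\les H.$$
Then $|a-1|^2\les H$, and we may take $a=1$.

For $0<y<m/2<x$ we have $k(y)\les1+\fq(a(x)^{-3}\tau(y),\bar\tau(y))$. Averaging in $x$ gives $\int_0^yk\les y+H$. So $1/r\les x^{-1/3}+Hx^{-4/3}$ on $I$ by \eqref{r}. Integrating $\min\{1/r,1/\ep\}$ proves \eqref{co-b}.

Finally, we use $|s-\bar s|\le(\sqrt s-\sqrt{\bar s})^2+2\sqrt{\bar s}|\sqrt s-\sqrt{\bar s}|$ and $\bar\tau\les(m-x)^{-1/\ga}$. By \eqref{co-a},
\begin{equation}\label{L1in}
\int_{-1}^{m-\delta}|\tau-a^3\bar\tau|dx\les H\delta^{-1}+H^{1/2}\delta^{-1/(2\ga)}.
\end{equation}
Under \eqref{PV}, the remaining interval contributes $O(\delta^{1-1/\ga})$ for $\delta\le1/N$. Taking $\delta\sim H^{\ga/(2\ga-1)}$ proves \eqref{co-c}. \hfill$\Box$

To pass to Eulerian variables we shall use the following fact:
\begin{equation}\label{Eul}
\tau\to\bar\tau\ {\rm in}\ L^1(J),\ \ \cN\les1,\ \ F(\tau)\to F(\bar\tau)\quad\Longrightarrow\quad\rho\to\bar\rho\ {\rm in}\ L^1\cap L^{4/3}(\mathbb R^3).
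\end{equation}
Indeed, $r\to\bar r$ uniformly, so $\rho\rightharpoonup\bar\rho$ in $L^{4/3}$, with bounded supports. By \eqref{r}, $W$ converges, and hence so does $U$. With the strictly convex function $\mathcal A(\rho)=\rho h(\rho^{1/3})$, it follows that the integral of $\mathcal A(\rho)-\mathcal A(\bar\rho)-\mathcal A'(\bar\rho)(\rho-\bar\rho)$ over $\mathbb R^3$ tends to zero. This gives convergence in measure. The integrand dominates a multiple of $\rho^{4/3}$ for large $\rho$, which proves \eqref{Eul}.

\begin{lemma}\label{l-mult}
Consider a weak solution on a compact time interval. Let $\eta=\eta_1+c\tau$, where $c$ is a constant. Assume that $|\eta_1|\les\tau$, that $\eta_1=0$ on $\{r\le\ep\}$ for some $\ep>0$, and that $\eta_1$ is absolutely continuous in $t$ with $\partial_t\eta_1\in L^1_{x,t}$. Put $\psi=\int_{-1}^x\eta\,dy$, $\varphi=\psi/r^2$ and $X=\int_Iu\varphi\,dx$. Then, for any bounded $\la(t)$,
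\begin{equation}\label{mult}
\int(P+\la-p)\eta=-\dot X+\int_Iu\varphi_t\,dx-\int(\sigma-\la)\eta.
\end{equation}
\end{lemma}

{\em Proof}. The terms with $\la$ cancel. For $\eta=\tau$, \eqref{mult} is \eqref{vir}, because $\varphi=r/3$ and $\int\sigma\tau=\nu_2\dot V$. For $\eta=\eta_1$, multiply \eqref{eq} by $\eta$ and integrate. This is allowed since $B$, $P$ and $Q$ are bounded on $\{r\ge\ep\}$. Fubini's theorem gives $\int B\eta=X$ and $\int(B\eta_t-Q\eta)=\int_Iu\varphi_tdx$. \hfill$\Box$

The constant $c$ may be replaced by a smooth function of $t$. Take $\eta=\tau\,{\rm div}\,\Phi$, where $\Phi$ is a smooth radial vector field whose divergence is independent of $r$ near $r=0$. Then \eqref{mult} is the Eulerian weak form of \eqref{NSP-b}--\eqref{NSP-c} with test field $\Phi$. Every smooth radial field is a $C^1$ limit of such fields. The continuity equation holds because $\rho r^2dr$ is the image of the measure $dx$ on $I$ under $r(\cdot,t)$. This justifies the comment after Definition \ref{def}.

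\subsection{Estimates leading to collapse}\label{s-col}
This subsection consists of Lemmas \ref{l-pt} and \ref{l-vir}, which hold for both pressure laws, and their consequences for white dwarfs.

\begin{lemma}\label{l-pt}
For a.e. $x\in J$ and all $0\le t_1<t<T$,
\begin{equation}\label{pt}
\frac{\tau(x,t)}{R^\beta(t)}\les\frac{\tau(x,t_1)}{R^\beta(t_1)}+(m-x)^{-1/\ga}\max_{[t_1,t]}R^{4/\ga-\beta}+\int_{t_1}^tR^{-\beta}\sigma^2\tau\,ds,
\end{equation}
with a constant independent of the solution. The last term may be omitted if $|B(x,\cdot)|\le1$ on $[t_1,t]$.
\end{lemma}

{\em Proof}. By H\"older's inequality,
$$B^2\le Q\int_{x_+}^m\frac{dy}r\le Q\Big(\int_{x_+}^m\frac y{r^4}dy\Big)^{1/4}\Big(\int_0^my^{-1/3}dy\Big)^{3/4}\les QP^{1/4}.$$
Therefore
\begin{equation}\label{BPQ}
|B|^{8/5}\les P+Q.
\end{equation}
Since $8/5>1$, the function $\Gamma(B)=\int_0^B\min\{1,|s|^{-8/5}\}ds$ is bounded. Set
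$$Z=\tau R^{-\beta}e^{\Gamma(B)/\nu},$$
with $Z=0$ where $\tau=0$. Then $Z\sim\tau R^{-\beta}$, and $Z$ is continuous in $t$. Where $\tau>0$, \eqref{eq} gives
$$\nu Z_t/Z=(1-\Gamma'(B))\sigma+\Gamma'(B)(p-P-Q).$$
Suppose that $p\le P/2$. If $|B|\le1$, the right side is nonpositive. If $|B|>1$, then by \eqref{BPQ} it is at most $|\sigma|-c\le\sigma^2/(4c)$ for some $c>0$. Thus
\begin{equation}\label{Zt}
Z_t\le CR^{-\beta}\sigma^2\tau\,\mathbf 1_{\{|B|>1\}}\qquad{\rm where}\ \tau>0\ {\rm and}\ p\le P/2.
\end{equation}
Let $s$ be the supremum of the times in $[t_1,t]$ at which $\tau=0$ or $p>P/2$, and let $s=t_1$ if there are none. Then $s=t_1$, or $\tau(x,s)=0$, or else at time $s$
$$\tau^{-\ga}\gtrsim p\ge P/2\gtrsim(m-x)R^{-4}.$$
In each case $Z(x,s)$ is controlled by the first two terms on the right of \eqref{pt}. Integrating \eqref{Zt} over $(s,t)$ finishes the proof. \hfill$\Box$

If $K+\cN$ is bounded, then $|B|\les(m-x)^{1/2}$ for $x\ge m/2$, by \eqref{r}. In that case the last term of \eqref{pt} is absent for $x$ near $m$.

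For $0<y\le m$, let $\bar\tau$ be a rescaled Lane-Emden star on $(0,y)$ for which \eqref{sharp} is an equality. For $0<\delta\le1$ put
$$\bar r_\delta=(\bar r^3+\delta^3)^{1/3},\qquad\bar W_\delta=\int_0^y\frac{gx}{\bar r_\delta}dx.$$
By monotone convergence,
\begin{equation}\label{Wd}
\lim_{\delta\to0}\bar W_\delta=3\cK\Big(\frac y{m_c}\Big)^{2/3}\int_0^y\bar k\,dx.
\end{equation}

\begin{lemma}\label{l-vir}
Let $t+1<T$, let $\la\ge0$ be a bounded function of time, and let $\varrho=\max_{[t,t+1]}r(y,\cdot)$. Then
\begin{equation}\label{key}
\Big[\bar W_\delta-\int_0^y\bar k\,h'(k)dx+\la\frac{r^4(y,\cdot)}{\bar r_\delta(y)}\Big]_t\le C(\delta)\big(d^2+d\varrho^{3/2}+d_\la\varrho^{5/2}\big),
\end{equation}
with a constant independent of the solution.
\end{lemma}

{\em Proof}. On $(-1,0)$ set $\bar\tau=0$, $\bar k=\infty$ and $\bar r_\delta=\delta$. Let $\mu=r/\bar r_\delta$. Young's inequality gives
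\begin{equation}\label{young}
\partial_x\big(r^4/\bar r_\delta\big)=4\mu\tau-\mu^4\bar\tau\le\min\big\{3\bar k\tau^{1/3},\ 4r/\delta\big\}\,\tau\qquad{\rm on}\ (-1,y).
\end{equation}
We apply Lemma \ref{l-mult} with $\eta=b\tau$, where
$$b=\min\big\{3\bar k\tau^{1/3},\ 4(r-\ep)_+/\delta\big\}\mathbf 1_{\{x<y\}}.$$
By \eqref{young}, $\psi\ge r^4/\bar r_\delta-4\ep r^3/(3\delta)$ on $(-1,y]$, and $\psi\ge0$ everywhere. So \eqref{fub} gives
$$\int(P+\la)\eta\ge\bar W_\delta+\la\frac{r^4(y,\cdot)}{\bar r_\delta(y)}-\frac{4\ep}\delta(W+\la V).$$
For the pressure,
$$\int p\eta\le\int_0^y3\bar k\,p\,\tau^{4/3}dx=\int_0^y\bar k\,h'(k)dx.$$

The remaining estimates depend on $\delta$ but not on $\ep$. We have $|\eta_t|\les r|\tau_t|+|u|\tau$, so $|\psi_t|\les r^{5/2}D^{1/2}$ by \eqref{u}. Hence
$$u\varphi_t=\frac{u\psi_t}{r^2}-\frac{2u^2\psi}{r^3}\le CD.$$
Also $\|b\|\les\varrho^{5/2}$, so $|\int(\sigma-\la)\eta|\les\|\sigma-\la\|\varrho^{5/2}$. Finally, $\psi\les\min\{r,\varrho\}^4$ and \eqref{u} give $|X|\les D^{1/2}\varrho^{3/2}$. Apply $[\,\cdot\,]_t$ to \eqref{mult} and let $\ep\to0$. \hfill$\Box$

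{\em Proof of Proposition \ref{prop2}}. Let $y>m_c$. Since $h'\le3\cK$, \eqref{Wd} shows that the left side of \eqref{key} with $\la=0$ is bounded below by a positive constant, if $\delta$ is small. As $d_0\les d$, we obtain for both pressure laws
\begin{equation}\label{dlow}
d^2\ge c(y)(1+\varrho)^{-5},\qquad m_c<y\le m.
\end{equation}
The case $y=m$ is \eqref{Bb}.

To prove \eqref{A}, let $R_*=\max_{[0,t]}R$ be attained at $t_*$, and let $\Lambda>1$. If $R_*>\Lambda R_0$, let $t_1$ be the last time before $t_*$ at which $R=R_*/\Lambda$. Integrating \eqref{pt} over $J$ gives
$$R_*^3\le C\Lambda^{\beta-3}R_*^3+C\Lambda^\beta\Big(R_*^{4/\ga}+\int_0^tD\,ds\Big).$$
Since $\beta<3$, we can fix $\Lambda$ with $C\Lambda^{\beta-3}\le1/2$. Since $4/\ga<3$, \eqref{A} follows. \hfill$\Box$

{\em Proof of Theorem \ref{th2}(i) for $M=M_c$}. We may assume $T=\infty$. If $\int_0^\infty D\,dt=\infty$, then $E\to-\infty$, and so $\cN\to\infty$. Otherwise $R$ is bounded by \eqref{A}, and $d\to0$ as $t\to\infty$. Take $y=m$ and $\la=0$ in \eqref{key}, and let first $t\to\infty$ and then $\delta\to0$. By \eqref{Wd},
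$$\Big[\int_I\bar k\,\big(3\cK-h'(k)\big)dx\Big]_t\to0.$$
Here $\bar k>0$, and $3\cK-h'$ is positive and decreasing. So there are times $s(t)\in[t,t+1]$ at which $k\to\infty$ in measure, and hence $\cN(s(t))\to\infty$. By \eqref{en}, $r(x,s(t))\to0$ for each $x<m_c$. By \eqref{u}, $r(x,t)\to0$ as well. \hfill$\Box$

\subsection{Decay estimates}\label{s-dec}
Let $\tau^\flat$ be a fixed configuration with no cavity, and let $\Lambda\ge2$ and $\ep>0$. Let $\chi(r)$ vanish for $r\le\ep$, equal one for $r\ge2\ep$, and be linear in between. Set
$$\tilde\tau=\max\{\tau^\flat,\ \Lambda^{-3}\tau\},\qquad z=\min\{(\tau/\tau^\flat)^{1/3},\ \Lambda\},\qquad b=\chi(r)z-1,$$
with $z=\Lambda$ on $(-1,0)$. Since $U(\tilde\tau)\le U(\tau^\flat)$, \eqref{Wc} gives
\begin{equation}\label{tilde}
F_\la(\tilde\tau)\le F_\la(\tau^\flat)+\Lambda^{-3}\int(P[\tau^\flat]+\la)(\tau-\Lambda^3\tau^\flat)_+.
\end{equation}

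\begin{lemma}\label{l-rel}
For $t+1<T$ and any bounded function $\la\ge0$ of time,
\begin{equation}\label{rel}
\big[E+\la V-F_\la(\tilde\tau)\big]_t\les\Lambda\big(\cN(\ep\cN)^{1/2}+\la\ep^3+\mathcal I_\ep d^2\big)+d\big(\ep^{1/2}+\mathcal I_\ep\|b\|\big)+d_\la\|b\|.
\end{equation}
On the right, $\cN$, $\la$, $\mathcal I_\ep$ and $\|b\|$ stand for their suprema over $[t,t+1]$. The constant is independent of the solution and of $\tau^\flat,\Lambda,\ep$.
\end{lemma}

{\em Proof}. Apply Lemma \ref{l-mult} with $\eta=b\tau$. Since $b=(z-1)-(1-\chi)z$, \eqref{id} gives
$$\int(P+\la-p)\eta\ge\frac13\big(F_\la(\tau)-F_\la(\tilde\tau)\big)-\Lambda\int_{\{r<2\ep\}}(P+\la)\tau\,dx.$$
The last term is estimated by \eqref{cen}. Next, $|\eta_t|\les\Lambda(|\tau_t|+|u|\chi'\tau)$, so $|\psi_t|\les\Lambda r^{3/2}D^{1/2}$ by \eqref{u}. Also $|\psi|\les\Lambda r^3$. Hence $|u\varphi_t|+u^2\les\Lambda D/r$. On $\{r\le\ep\}$ we have exactly $\varphi=-r/3$, so that $u\varphi_t=-u^2/3$. Therefore
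$$\int_Iu\varphi_t\,dx\le-\frac23K+C\Lambda D\,\mathcal I_\ep.$$
Finally, $|\varphi|\les r^{-1/2}\|b\|$ gives $|X|\les D^{1/2}(\ep^{1/2}+\mathcal I_\ep\|b\|)$, and $|\int(\sigma-\la)\eta|\le\|\sigma-\la\|\,\|b\|$. Applying $[\,\cdot\,]_t$ to \eqref{mult} proves \eqref{rel}. \hfill$\Box$

\begin{lemma}\label{l-dis}
Assume either \eqref{WD}, $m<m_c$ and $\ell=1$, or \eqref{SM}, $m=m_c$ and $\ell\ge1/N$. Let $\bar\tau$ be the equilibrium or a fixed Lane-Emden star, respectively. Suppose that $R\le N\ell$ and $\cN\le N/\ell$ on $[t,t+1]$, and that
$$H:=\ell\big(\cE(t)-F(\bar\tau)\big)\le N.$$
Put $\delta^2=\ell^5(\cE(t)-\cE(t+1))$. Then $H^2\les\delta^2$. If $\ell^{-3}\tau(\cdot,t)$ satisfies the bound in \eqref{PV}, then
\begin{equation}\label{loj}
H^{2-\alpha}\les\delta^2.
\end{equation}
The constants depend on the solution and on $\ell$ only through $N$.
\end{lemma}

{\em Proof}. We may assume $H>0$. Under \eqref{SM} we have $F(\ell^{-3}\tau)=\ell F(\tau)$ and $F(\bar\tau)=0$. So in both cases Lemma \ref{l-coer} applies to $\ell^{-3}\tau(\cdot,s)$ for all $s\in[t,t+1]$. Let $a$ be the number it provides at $s=t$. We use Lemma \ref{l-rel} with
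$$\la=0,\qquad\tau^\flat=(a\ell)^3\bar\tau,\qquad\ep=\kappa H^3\ell.$$
Then $F(\tau^\flat)=F(\bar\tau)$ and $P[\tau^\flat]\les\ell^{-4}(m-x)$. Moreover,
$$\big\|\sqrt{\tau(s)}-\sqrt{\tau(t)}\big\|_{L^2(J)}\les d\le\ell^{-5/2}\delta.$$
Since $(\tau-\Lambda^3\tau^\flat)_+\les(\sqrt\tau-\sqrt{\tau^\flat})^2$, it follows from \eqref{tilde} and \eqref{co-a} that
$$\ell\big(F(\tilde\tau)-F(\bar\tau)\big)\les\Lambda^{-3}(H+\delta^2).$$
Also $\ell\Lambda\cN(\ep\cN)^{1/2}\les\Lambda\kappa^{1/2}H$. Fix $\Lambda$ large and then $\kappa$ small, so that these two terms contribute at most $H/2+C\delta^2$ when \eqref{rel} is multiplied by $\ell$.

With these choices, \eqref{co-b} gives $\mathcal I_\ep\les1/\ell$. From $|z-1|\sqrt\tau\les|\sqrt\tau-\sqrt{\tau^\flat}|$ we get
$$\|b\|\les\ell^{3/2}(\zeta+\delta+H),\qquad{\rm where}\quad\zeta^2=\|\ell^{-3}\tau(\cdot,t)-a^3\bar\tau\|_{L^1(J)}.$$
Since $[E]_t\ge\cE(t+1)=\cE(t)-\ell^{-5}\delta^2$, \eqref{rel} now yields
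$$H\les\delta^2+\delta(\zeta+H).$$
In general $\zeta\les1$. Under \eqref{PV}, $\zeta\les H^{\alpha/2}$ by \eqref{co-c}. Both claims follow. \hfill$\Box$

{\em Proof of Theorem \ref{th2}(ii)}. Here $K+\cN+\int_0^tD\,ds$ is bounded, so $R\sim1$ by \eqref{r} and \eqref{A}. Let $H_n=\cE(n)-F(\bar\tau)$. Lemma \ref{l-dis} gives $H_n^2\les H_n-H_{n+1}$, and hence $H_n\les1/n$. By \eqref{pt} with $t_1=0$,
\begin{equation}\label{maj}
\frac{\tau(x,t)}{R^3(t)}\les\tau_0(x)+(m-x)^{-1/\ga}+\int_0^T\sigma^2\tau\,ds,
\end{equation}
and the right side is a fixed function in $L^1(J)$. With \eqref{L1in}, this gives $\tau\to\bar\tau$ in $L^1(J)$. Convergence follows from \eqref{Eul}.

Under \eqref{PV}, Lemma \ref{l-pt} and the comment after it give $\tau\les(m-x)^{-1/\ga}$ near $x=m$, uniformly in time. So \eqref{loj} applies, and $H_n\les n^{-1/(1-\alpha)}=n^{-2+1/\ga}$. The rate for $\tau$ follows from \eqref{co-c}. \hfill$\Box$

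\subsection{Estimates for supermassive stars}\label{s-sm}
We now assume \eqref{SM} and prove Theorem \ref{th3}. Write $L=\int_Iru\,dx$. The virial identity becomes
\begin{equation}\label{vir2}
\dot Y=K+E,\qquad Y=L+3\nu_2V.
\end{equation}

{\em Step 1}. In this step we derive a self-similar energy estimate, assuming that $T=\infty$ and $\cE\ge0$ for all $t$. Set
$$\ell=(1+t)^{1/4},\qquad\omega=3\dot\ell/\ell,\qquad\la=\nu_2\omega=\la_0\ell^{-4},\qquad\la_0=3\nu_2/4,$$
and
$$D_*=\int\Big[\nu_2\Big(\frac{\tau_t}\tau-\omega\Big)^2+\frac43\nu_1\Big(\frac{\tau_t}\tau-3\frac{\dot R}R\Big)^2\Big]\tau=D-2\la\dot V+\la\omega V.$$
Then $\|\sigma-\la\|^2\le\nu D_*$ and $D\les D_*+\omega^2V$. The energy inequality and \eqref{vir2} give, in integrated form,
\begin{equation}\label{ss}
\frac d{dt}\big\{\ell(\cE+\la V)-\dot\ell L\big\}\le-\ell D_*-\dot\ell K-\ddot\ell L.
\end{equation}
Since $\int_0^\infty D\,dt\le E(0)$, \eqref{u} gives $R\les(1+t)^{1/3}$ and $|L|\les(1+t)^{1/6}D^{1/2}$. Thus $\ddot\ell L$ is integrable, and every unit interval contains a time at which $|\dot\ell L|\les1$. Integrate \eqref{ss} up to such times, and use \eqref{u} and the monotonicity of $\cE$ in between. We obtain
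\begin{equation}\label{ssb}
R\les\ell,\qquad\cE\les1/\ell,\qquad\int_0^\infty\ell D_*\,dt<\infty.
\end{equation}
Since $\sum_n\ell(n)^{-4}=\infty$, there is a sequence of intervals $[n,n+1]$, $n\to\infty$, on which
\begin{equation}\label{good}
d_\la=o(\ell^{-5/2}),\qquad d\les\ell^{-5/2}.
\end{equation}
On these intervals the right side of \eqref{key} with $y=m$ tends to zero. Letting $\delta\to0$ afterwards and using \eqref{Wd}, we conclude that
\begin{equation}\label{concl}
m\le m_c,\qquad{\rm and}\qquad\liminf_{t\to\infty}t^{-1/4}R(t)=0\ \ {\rm if}\ m=m_c.
\end{equation}

{\em Step 2}. In this step we prove (i). Let $m>m_c$; we may assume $T=\infty$. By \eqref{concl}, $\lim_{t\to\infty}\cE<0$. If this limit is $-\infty$, then $\cN\to\infty$. Otherwise $d\to0$, and \eqref{dlow} and \eqref{u} show that $r(y,t)\to\infty$ for every $y>m_c$. Suppose that $\cN(t_j)$ is bounded for some $t_j\to\infty$. Then \eqref{sharp} with $y=m_c$, \eqref{r} and dominated convergence give
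$$E(t_j)\ge-\int_{m_c}^m\frac{gx}{r(x,t_j)}dx\to0,$$
a contradiction. So $\cN\to\infty$.

{\em Step 3}. In this step we prove (ii). Let $m<m_c$. By \eqref{sharp}, $K+\cN\les E$. Hence Step 1 applies, $K+\cN\les1/\ell$, and $\dot\ell L\to0$. By \eqref{ss}, $\ell(\cE+\la V)$ has a limit $e_\infty$.

Let $\bar\tau$ be the equilibrium with surface pressure $\la_0$. Apply Lemma \ref{l-rel} on the intervals \eqref{good}, with $\tau^\flat=\ell(n)^3\bar\tau$, $\ep=\kappa\ell(n)$ and $0<\kappa<1$. By \eqref{tilde},
$$\ell(n)F_\la(\tilde\tau)\le F_{\la_0}(\bar\tau)+C\Lambda^{-3}.$$
Also $\mathcal I_\ep\le m/\ep$ and $\|b\|\les\Lambda\ell^{3/2}$. Multiply \eqref{rel} by $\ell(n)$ and let $n\to\infty$. This gives
$$e_\infty\le F_{\la_0}(\bar\tau)+C\Lambda^{-3}+C\Lambda\kappa^{1/2}.$$
Now let $\kappa\to0$ and then $\Lambda\to\infty$. Since $F_{\la_0}(\bar\tau)\le F_{\la_0}(\ell^{-3}\tau)\le\ell(\cE+\la V)$, we find that $F_{\la_0}(\ell^{-3}\tau)\to F_{\la_0}(\bar\tau)$. As $\la_0>0$, \eqref{co-a} gives $\ell^{-3}\tau\to\bar\tau$ in $L^1(J)$. Then (ii) follows from \eqref{Eul}.

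{\em Step 4}. In this step we prove (iii). Let $m=m_c$. Then $0\le K\le E\le E(0)$, so $Y$ is nondecreasing and $|L|\les RE^{1/2}$.

Suppose first that $Y\le0$ on $[0,T)$; we may assume $T=\infty$. Then $j=\int_Ir^2dx$ satisfies $\frac{d}{dt}j=2L\le-2\nu_2R^3\le-cj^{3/2}$. So $j\to0$, and the solution collapses.

Suppose now that $Y(t_0)>0$. Then $R\gtrsim1$, $R(s)\les R(t)$ for $s\le t$, and $Y\sim R^3$ for $t\ge t_0$. Since $4/\ga=3>\beta$, \eqref{pt} again gives \eqref{maj}. Hence there is $y<m$ such that $r(y,t)\ge R(t)/2$ for all $t$. Using \eqref{sharp} with this $y$, we get $\cN\les E+1/R$. Thus $T=\infty$, and \eqref{ssb} gives
$$\cE+\cN\les1/R.$$
By Lemma \ref{l-pt} and the comment after it, $R^{-3}\tau\les(m-x)^{-3/4}$ near $x=m$. We can therefore apply \eqref{loj} on $[n,n+1]$, with $\alpha=1/5$ and with the scale $\ell$ of Lemma \ref{l-dis} equal to $R(n)$. With subscripts denoting values at integer times, this gives
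\begin{equation}\label{rec}
\cE_n-\cE_{n+1}\gtrsim\cE_n^{9/5}R_n^{-16/5}.
\end{equation}
By \eqref{vir2}, $\cE_{n+1}\le Y_{n+1}-Y_n\le2\cE_n$. Hence, for $n\ge t_0$,
$$Y_n^{-1/15}-Y_{n+1}^{-1/15}\les\cE_nR_n^{-16/5}\les\cE_n^{1/5}-\cE_{n+1}^{1/5}.$$
Let $Y_\infty=\lim Y\in(0,\infty]$. Summation gives
\begin{equation}\label{drift}
Y_n^{-1/15}-Y_\infty^{-1/15}\les\cE_n^{1/5}.
\end{equation}

If $Y_\infty=\infty$, then \eqref{drift} implies $Y_{n+1}-Y_n\gtrsim Y_{n+1}^{-1/3}$. So $Y_n\gtrsim n^{3/4}$ and $R\gtrsim t^{1/4}$, contrary to \eqref{concl}. Thus $Y_\infty<\infty$ and $R\sim1$. Now \eqref{rec} gives $\cE\les(1+t)^{-5/4}$. By \eqref{vir2} and \eqref{co-c},
$$|\nu_2R^3-Y_\infty|+\|\tau-a(t)^3\bar\tau\|_{L^1(J)}\les(1+t)^{-1/4}.$$
The second term controls $|R^3-a(t)^3\bar R^3|$, so $a(t)$ converges at the same rate. Together with \eqref{Eul}, this proves (iii).

{\em Step 5}. In this step we prove (iv). For small $E(0)$ we have $Y(0)\ge\nu_2R_0^3/2$, so we may take $t_0=0$ in Step 4. For $m-y\le1/N$, the integral over $(y,m)$ of the right side of \eqref{maj} is $O((m-y)^{1/4}+E(0))$. So $y$ can be chosen depending only on $N$. The same is then true of the constants in the first two bounds of \eqref{ssb}, in \eqref{rec} and in \eqref{drift}. For small $E(0)$, \eqref{drift} with $n=0$ gives $Y_\infty-Y(0)\les E(0)^{1/5}$. Hence $|R^3-R_0^3|\les E(0)^{1/5}$. By \eqref{co-c}, $\|\tau-a(t)^3\bar\tau\|_{L^1(J)}\les E(0)^{1/5}$. It follows that $|a(t)^3\bar R^3-R_0^3|\les E(0)^{1/5}$, which proves (iv). \hfill$\Box$

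\subsection{Construction of weak solutions}\label{s-ex}
It remains to prove the existence statement of Theorem \ref{th1}. The proof consists of four steps.

{\em Step 1}. In this step we construct approximate solutions. Divide $I$ into $2^n$ cells of length $\Delta$, and let $\langle\cdot\rangle$ denote the cell average. We seek $\tau=\tau_n$, positive and constant on each cell and zero on $(-1,0)$, such that
\begin{equation}\label{gal}
\partial_t\langle B\rangle=p-\sigma-\langle P+Q\rangle\qquad{\rm on}\ I.
\end{equation}
All quantities are computed from $\tau_n$ by the previous formulas. The map $\tau_t\mapsto\langle B\rangle$ is linear, and $\int_I\langle B\rangle\tau_tdx=2K$. So \eqref{gal} is a nondegenerate second order system of ordinary differential equations.

Let $\tau_n(0)=\langle\tau_0\rangle$. Let $u_n(0)$ be the $L^2(I)$ projection of $u_0$ onto the functions $r_n(x,0)^{-2}\int_0^x\eta\,dy$ with $\eta$ constant on cells. By Jensen's inequality and \eqref{r}, $\limsup E_n(0)\le E(0)$. Multiplying \eqref{gal} by $\tau_t$ gives $\dot E+D=0$. In the same way, \eqref{mult} holds for every $\eta$ which is constant on cells, zero on $(-1,0)$ and Lipschitz in $t$. In particular \eqref{vir} holds.

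Fix $0<y<\min\{m,m_c\}$. The bounds \eqref{en} and \eqref{Aode} hold uniformly in $n$. With \eqref{u}, they show that $\tau_n$ exists until $A_n=\int_0^yr_ndx$ reaches zero. Extend $A_n$ by zero afterwards. Along a subsequence, $A_n\to A$ locally uniformly. Let $T\in(0,\infty]$ be the first zero of $A$. For each $T'<T$ and large $n$,
$$K_n+\cN_n+R_n+R_n^{-1}+\int_0^{T'}D_n\,dt\les1\qquad{\rm on}\ [0,T'].$$
Below, constants may depend on $T'$, and we pass to diagonal subsequences.

{\em Step 2}. In this step we prove convergence on $(\delta,m)$ for each $\delta>0$, with constants depending on $\delta$. By Helly's theorem and \eqref{u}, $r_n(x,\cdot)\to r(x,\cdot)$ uniformly on $[0,T']$ for each $x\in(0,m]$. By \eqref{r}, $B_n$, $P_n$ and $Q_n$ are bounded for $x\ge\delta$, and $B_n$ is uniformly H\"older continuous in $x$ there.

For a dyadic interval $I'\subset(\delta,m)$ and large $n$, \eqref{gal} gives
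$$\frac d{dt}\int_{I'}B\tau\,dx=\int_{I'}\big\{B\tau_t+(p-P-Q-\sigma)\tau\big\}dx.$$
This is bounded in $L^2(0,T')$, and so is the derivative of $\int_{I'}\tau\,dx\ge|I'|^4\cN^{-3}$. Thus the $\tau_n$-weighted means of $B_n$ over $I'$ are equicontinuous in time. As $I'$ is arbitrarily short, $B_n$ is equicontinuous on $[\delta,m]\times[0,T']$, and we may assume that it converges uniformly.

Consequently $u_n=-r_n^2\partial_xB_n$ converges weakly in $L^2(I)$ at every time. The limit $u=r_t$ is weakly continuous, and $u(0)=u_0$. By \eqref{u}, $r_n^2u_n$ is bounded in $L^2(0,T';BV)$. The inequality $\|f\|_{L^2}\le\ep\|f\|_{BV}+C(\ep)\|f\|_{H^{-1}}$ then shows that $u_n\to u$ in $L^2((\delta,m)\times(0,T'))$.

Write \eqref{gal} as
\begin{equation}\label{ode}
\partial_t\xi_n=p(1/\tau_n)-\langle P_n+Q_n\rangle,\qquad\xi_n=\nu\ln\tau_n-4\nu_1\ln R_n+\langle B_n\rangle.
\end{equation}
Since $p\ge0$, and $p\le p(1)$ when $\tau\ge1$, this gives
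$$\langle\tau_0\rangle\les\tau_n\les1+\langle\tau_0\rangle,\qquad k_n\les\langle\tau_0^{-1/3}\rangle\qquad{\rm on}\ (\delta,m).$$
For a.e. fixed $x$, \eqref{ode} is a scalar equation for $\xi_n$. Its initial values converge, $R_n$ and $\langle B_n\rangle$ converge uniformly, and $\langle P_n+Q_n\rangle$ converges in $L^1(0,T')$. By Gronwall's inequality, $\tau_n(x,\cdot)$ converges uniformly to a positive function $\tau(x,\cdot)$ satisfying \eqref{eq}. By the bounds above, $\tau_n\to\tau$ and $k_n\to k$ in $L^1(\delta,m)$ at every time. Define $\tau=r^3(0+,t)/3$ on $(-1,0)$. Then $r^3=3\int_{-1}^x\tau\,dy$.

{\em Step 3}. In this step we prove that no energy concentrates at $x=0$:
\begin{equation}\label{noconc}
\lim_{\delta\to0}\limsup_{n\to\infty}\int_0^{T'}\!\!\int_0^\delta(u_n^2+k_n)\,dx\,dt=0.
\end{equation}
We drop the index $n$. At a given time, call a cell {\em $\ep$-inner} if $r\le\ep$ at its right endpoint, and {\em $\ep$-outer} otherwise. Since $r^3$ is affine on cells, the integral of $1/r$ over an $\ep$-outer cell is at most $C\Delta/\ep$.

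In \eqref{mult}, let $\psi$ be the piecewise linear interpolant of $\min\{r,\ep\}^3/3$. Then $0\le\eta\le\tau$ and $\psi\le\min\{r,\ep\}^3/3$. Using \eqref{cen}, we get $|X|\les\ep$, $\int P\eta\les\ep^{1/2}$ and $|\int\sigma\eta|\les\ep^{3/2}D^{1/2}$. On the $\ep$-inner cells, $\eta=\tau$ and $u\varphi_t=u^2/3$. On the first $\ep$-outer cell, $|u\varphi_t|\les D/r$. On the remaining cells, $u\varphi_t=-2\ep^3u^2/(3r^3)$. Therefore, for $\ep\le1$,
$$\int_0^{T'}\!\!\int_{\ep\text{-inner}}(u^2+p\tau)\,dx\,dt\les\ep^{1/2}+\frac\Delta\ep+\int_0^{T'}\!\!\int_{I\cap\{r>\ep\}}\frac{\ep^3}{r^3}u^2\,dx\,dt.$$
The sum of the last term over all $\ep=2^{-i}$ is bounded. So for every $j$ and $n$, this term is $O(1/j)$ for some $\ep\in[4^{-j},2^{-j}]$. Hence the left side with $\ep=4^{-j}$ is $O(1/j)$ for large $n$. Since $k\les1+p\tau$, the $4^{-j}$-inner cells contribute $O(1/j+\delta)$ to \eqref{noconc}.

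Now fix $\ep=4^{-j}$. By \eqref{u}, the $\ep$-outer cells contribute $O(\delta/\ep)$ to the integral of $u^2$ in \eqref{noconc}. Let a cell with right endpoint $x_i$ be $\ep$-outer at a time $t\ge t_*$. If $t_*>0$ is small, depending on $\ep$, then $r(x_i,\cdot)\ge\ep/2$ on $[t-t_*,t]$ by \eqref{u}. The average of $\int_x^mf\,dy$ over this cell equals $\int_I\theta f\,dy$, with a weight $0\le\theta\le\min\{1,r^3/r^3(x_i)\}$. Thus
$$|\langle B\rangle|+\langle P+Q\rangle\le C(\ep)\qquad{\rm on}\ [t-t_*,t].$$
By \eqref{ode}, $\partial_t\xi\ge c(\ep)e^{-4\xi/(3\nu)}-C(\ep)$ there. Hence $k\le C(\ep,t_*)$ on this cell at time $t$, whatever its earlier value. The times $t<t_*$ contribute $O(t_*)$. Letting $\delta\to0$, $t_*\to0$ and $j\to\infty$, in this order, proves \eqref{noconc}.

{\em Step 4}. In this step we verify Definition \ref{def}. By Steps 2 and 3, $K_n$, $U_n$ and $\int_Ip_n\tau_ndx$ converge in $L^1(0,T')$. By \eqref{r}, $W_n\to W$ at every time. So \eqref{vir} holds. Let $\cE$ be a pointwise limit of the monotone functions $E_n$. Then $\cE=E$ a.e. By lower semicontinuity $\cE\ge E$ everywhere, and hence $\cE(0)=E(0)$.

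With $v=\sqrt\tau$ we have
$$D=4\nu_2\|v_t\|_{L^2(J)}^2+\frac{16}3\nu_1\Big\|v_t-\frac{3\dot R}{2R}v\Big\|_{L^2(J)}^2.$$
By the Cauchy inequality, $D_n$ does not increase if $\tau_n$ is replaced on $(-1,\delta)$ by its mean. The modified functions converge strongly by Step 2. Weak lower semicontinuity, as $n\to\infty$ and then $\delta\to0$, gives $\sqrt\tau\in H^1(0,T';L^2(J))$ and $\int_s^tD\le\liminf\int_s^tD_n$. This proves (a) and (c).

On a compact time interval on which the cavity is open, $B$, $P$ and $Q$ are bounded. As in Lemma \ref{l-mult}, \eqref{vir} can be written as
$$\frac d{dt}\int B\tau=\int\big\{B\tau_t+(p-P-Q-\sigma)\tau\big\}.$$
The same identity holds with $J$ replaced by $I$, by \eqref{eq}. Subtracting and dividing by the value of $\tau$ in the cavity gives \eqref{eq} on $(-1,0)$. This proves (b).

Finally, if $T<\infty$, then $A=\int_0^yr\,dx\to0$ as $t\to T$, and $\cN\to\infty$ by \eqref{r}. So the solution is maximal. \hfill$\Box$

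\begin{thebibliography}{99}
\bibitem{AB} J. F. G. Auchmuty and R. Beals, Variational solutions of some nonlinear free boundary problems, Arch. Rational Mech. Anal. 43 (1971).
\bibitem{BK} J. Bedrossian and I. Kim, Global existence and finite time blow-up for critical Patlak-Keller-Segel models with inhomogeneous diffusion, SIAM J. Math. Anal. 45 (2013).
\bibitem{CCH} V. Calvez, J. A. Carrillo and F. Hoffmann, Uniqueness of stationary states for singular Keller-Segel type models, Nonlinear Anal. 205 (2021).
\bibitem{Cao} H. Cao, Expanding solutions to free boundary 3D spherically symmetric compressible Navier-Stokes-Poisson equations near the Lane-Emden stars, arXiv:2511.18339.
\bibitem{Ch} S. Chandrasekhar, An Introduction to the Study of Stellar Structure, University of Chicago Press, 1939.
\bibitem{CL} G. Chen and Z. Lin, Collapse of white dwarfs above the Chandrasekhar mass, arXiv:2609.34075.
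\bibitem{CHLWW} G.-Q. Chen, F. Huang, T. Li, W. Wang and Y. Wang, Global finite-energy solutions of the compressible Euler-Poisson equations for general pressure laws with spherical symmetry, arXiv:2305.12615.
\bibitem{CCL} M. Cheng, X. Cheng and Z. Lin, Expanding solutions near unstable Lane-Emden stars, Comm. Math. Phys. 406 (2025).
\bibitem{CLW} M. Cheng, Z. Lin and Y. Wang, Turning point principle for the stability of viscous gaseous stars, arXiv:2301.07328.
\bibitem{DLYY} Y. Deng, T.-P. Liu, T. Yang and Z. Yao, Solutions of Euler-Poisson equations for gaseous stars, Arch. Ration. Mech. Anal. 164 (2002), 261--285.
\bibitem{DZ} B. Ducomet and A. Zlotnik, Stabilization and stability for the spherically symmetric Navier-Stokes-Poisson system, Appl. Math. Lett. 18 (2005), 1190--1198.
\bibitem{GW} P. Goldreich and S. Weber, Homologously collapsing stellar cores, Astrophys. J. 238 (1980).
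\bibitem{GHJ} Y. Guo, M. Had\v zi\'c and J. Jang, Continued gravitational collapse for Newtonian stars, Arch. Ration. Mech. Anal. 239 (2021).
\bibitem{HJ} M. Had\v zi\'c and J. Jang, Nonlinear stability of expanding star solutions of the radially symmetric mass-critical Euler-Poisson system, Comm. Pure Appl. Math. 71 (2018).
\bibitem{Ja} J. Jang, Local well-posedness of dynamics of viscous gaseous stars, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{JT} J. Jang and I. Tice, Instability theory of the Navier-Stokes-Poisson equations, Anal. PDE 6 (2013), 1121--1181.
\bibitem{KS} A. V. Kazhikhov and V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, J. Appl. Math. Mech. 41 (1977).
\bibitem{KL} H. Kong and H.-L. Li, Free boundary value problem to 3D spherically symmetric compressible Navier-Stokes-Poisson equations, arXiv:1806.08889.
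\bibitem{LY} E. H. Lieb and H.-T. Yau, The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics, Comm. Math. Phys. 112 (1987).
\bibitem{LWZ} T. Luo, Y.-L. Wang and H. Zeng, Nonlinear asymptotic stability of gravitational hydrostatic equilibrium for viscous white dwarfs with symmetric perturbations, Calc. Var. Partial Differential Equations 61 (2022).
\bibitem{LXZ} T. Luo, Z. Xin and H. Zeng, On nonlinear asymptotic stability of the Lane-Emden solutions for the viscous gaseous star problem, Adv. Math. 291 (2016).
\bibitem{We} S. Weinberg, Gravitation and Cosmology, Wiley, 1972.
\end{thebibliography}

\end{document}
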